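\documentclass{amsart}

\usepackage[margin=1.3in]{geometry}
\usepackage{amssymb,mathrsfs,tikz-cd}
\usepackage[bbgreekl]{mathbbol}
\usepackage[colorlinks=true]{hyperref}
\DeclareSymbolFontAlphabet{\mathbb}{AMSb}
\DeclareSymbolFontAlphabet{\mathbbl}{bbold}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\prism}{\mathbbl{\Delta}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\BG}{\mathbb{G}}
\newcommand{\BI}{\mathbb{I}}
\newcommand{\BD}{\mathbb{D}}
\newcommand{\BW}{\mathbb{W}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CR}{\mathcal{R}}
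\newcommand{\CU}{\mathcal{U}}
\newcommand{\SH}{\mathscr{H}}
\newcommand{\ST}{\mathscr{T}}
\newcommand{\FH}{\mathfrak{H}}
\newcommand{\Fg}{\mathfrak{g}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\LO}{L\widehat{\Omega}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\syn}{\mathrm{syn}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Rees}{Rees}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Tors}{Tors}
\DeclareMathOperator{\Disp}{Disp}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Lift}{Lift}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\GL}{GL}

\title[Displays of Arbitrary Type]{Grothendieck--Messing Theory for Prismatic Higher $(G,\mu)$-Displays of Arbitrary Type}
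\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend Grothendieck--Messing theory for prismatic higher $(G,\mu)$-displays from minuscule to arbitrary cocharacters. Suppose that the weights of $\mu$ on $\Lie G$ are bounded by $h$ and that $I^m=0$. Deformations along $S'\to S'/I$ correspond to lifts of a higher Hodge filtration when $hm\le p$, and there is a counterexample for every triple with $hm>p$. For all $h$, $m$ and $p$, deformations are classified by an explicitly bounded number of successive lifting problems of the same kind.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

The theorem of Grothendieck and Messing turns the deformation theory of $p$-divisible groups into linear algebra: along a thickening with nilpotent divided powers, lifting the group amounts to lifting the Hodge filtration inside its crystal \cite{Mes}. Zink proved the corresponding statement for displays \cite{Zin}.

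Langer and Zink introduced higher displays in order to treat crystalline cohomology in higher degrees \cite{LZ}. Displays with $G$-structure, whose type is a cocharacter $\mu$ of $G$, were studied by B\"ultel--Pappas \cite{BP} and Lau \cite{Lau}. Lau's definition allows any $\mu$. His deformation theorem requires $\mu$ to be $1$-bounded, which means minuscule when $G$ is reductive. In higher weights, Gregory and Langer constructed crystals of relative displays for certain smooth projective schemes \cite{GL}, and Gregory applied them to Calabi--Yau threefolds \cite{Gre}.

The same restriction on $\mu$ appears in the prismatic theory, which begins with the work of Ansch\"utz--Le Bras \cite{ALB}. Ito studied deformations over complete regular local rings \cite{Ito}. Hedayatzadeh and Partofard proved a Grothendieck--Messing theorem for adjoint-nilpotent displays of minuscule type along first-order thickenings of quasi-syntomic rings \cite[Theorem 7.6]{HP}. The most general theorem of this kind that we know is due to Gardner and Madapusi \cite[\S1.2]{GM}. It covers all nilpotent divided power thickenings and needs no adjoint-nilpotence, but it still requires $\mu$ to be $1$-bounded. Already $\GL_2$ with Hodge--Tate weights $0$ and $2$ is excluded.

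There are linear results in higher weights. Brun compared relative $K$-theory with relative cyclic homology for an ideal with $I^m=0$, in degrees below $p/(m-1)-2$ \cite{Bru}. For the ideal $(p)$ one has the Beilinson fiber square \cite{AMMN}, its version with coefficients \cite{Hau}, and the comparison of $F$-gauges over $W(k)$ with Fontaine--Laffaille modules \cite{TVX}.

This paper treats every cocharacter and every nilpotent thickening. Let $G$ be a smooth affine group scheme over $\BZ_p$ and $\mu$ a cocharacter defined over $\BZ_q$. Write $\Lie G_{\BZ_q}=\bigoplus\Fg_a$ for the weight decomposition under conjugation by $\mu^{-1}$. For $h\ge1$, we call $\mu$ \emph{$h$-bounded} if $\Fg_a=0$ for $a>h$. A \emph{prismatic higher $(G,\mu)$-display} over a $\BZ_q$-algebra $S$, or a \emph{display} for short, is a $G$-torsor of type $\mu$ on the syntomification $S^{\syn}$. Over quasi-syntomic rings these are the objects of \cite{HP}.

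When $h>1$ the ordinary Hodge filtration has to be refined. We reduce a display $\CD$ modulo the $h$-th step of the Nygaard filtration. This gives a $G$-torsor $\CE(\CD)$ over the quasi-syntomic sheaf of rings $\prism/\CN^h$, with a reduction $\FH(\CD)$ of its structure group to the display group. We call $\FH(\CD)$ the \emph{higher Hodge filtration}. It involves no Frobenius. For $h=1$ it is the usual Hodge filtration, and for $h\le p$ it can be expressed through derived de Rham cohomology (Remark \ref{deRham}).

In the following statements $m\ge2$, $S'$ is any $\BZ_q$-algebra, $I\subset S'$ is an ideal with $I^m=0$, and $\CD$ is any display over $S=S'/I$.

\begin{thm}[Theorem \ref{onestep}]\label{introA}
Assume that $\mu$ is $h$-bounded and that $hm\le p$. Then $\CE(\CD)$ has a canonical lift $\CE'$ to $S'$, which depends only on the prismatic crystal underlying $\CD$. The assignment $\CD'\mapsto\FH(\CD')$ is a natural bijection from the isomorphism classes of deformations of $\CD$ over $S'$ to the isomorphism classes of higher Hodge filtrations on $\CE'$ lifting $\FH(\CD)$.
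\end{thm}

The setting of \cite{HP} is contained in the case $h=1$, $m=2$. We claim no novelty for $h=1$, in view of \cite{GM}. For first-order thickenings the theorem reaches all $h\le p/2$. One would like to drop the numerical condition, but it cannot be relaxed at all.

\begin{thm}[Theorem \ref{sharp}]\label{introB}
Let $hm>p$. Take $G=\GL_2$, $S'=\BF_p[x]/x^m$, $I=(x)$ and $\CD=\CO\oplus\CO\{-h\}$, and let $\CE'$ be the constant lift of $\CE(\CD)$. Then no bijection between the two sets in Theorem \ref{introA} is compatible with the automorphisms of $\CD$. If $(h-1)m\ge p$, the two sets have different cardinalities.
\end{thm}

The case $m=p$ shows that nilpotent divided powers do not suffice for any $h\ge2$, however large $p$ is. What does hold in every weight is an iterated form of the theorem. The powers of $I$ induce a filtration $F^\bullet$ on prismatic cohomology. Working modulo $F^n$ gives notions of displays, torsors and higher Hodge filtrations \emph{of level $n$}. Let $\sB_n$ be the space of lifts of $\CD$ to level $n$.

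\begin{thm}[Theorem \ref{tower}]\label{introC}
Let $\mu$ be $h$-bounded, with no condition on $h$, $m$ and $p$. The space $\Def_{\CD}(S')$ of deformations of $\CD$ is the limit of the tower $\cdots\to\sB_2\to\sB_1=*$.
\begin{enumerate}
\item A point of $\sB_n$ determines a torsor of level $pn$. Lifting the point to $\sB_{pn}$ is equivalent to lifting its higher Hodge filtration to this torsor.
\item The map $\Def_{\CD}(S')\to\sB_{p^r}$ is bijective on isomorphism classes for
\[r=\lceil\log_p(hm)\rceil+\Big\lfloor\frac{2h-2}{2p-1}\Big\rfloor.\]
\end{enumerate}
\end{thm}

Thus $r$ successive lifts of a filtration classify all deformations. In the example of Theorem \ref{introB} the tower needs $\lceil\log_p(hm)\rceil$ steps, so $r$ is optimal for $h\le p$. The second summand can also be omitted if $\gr_IS'$ is quasi-syntomic. We do not determine its best value in the remaining cases.

We now outline the proof. As observed in \cite{HP}, the map $\prism_{S'}\to\prism_S$ is usually not surjective, even for semiperfectoid rings. We descend along $S'\to S$ itself. The terms of its derived \v Cech nerve differ from $S$ only in higher homotopy, and for them the quotients $\prism/F^n$ form a tower of square-zero extensions of animated frames. Frobenius carries $F^n$ into $F^{pn}$, which gives part (1) of Theorem \ref{introC}. The ring $\prism$ need not be complete for $F^\bullet$, but its Nygaard graded pieces are, and we show that displays are unchanged by Nygaard completion. Finally, an estimate for derived differential forms on $\gr_IS'$ shows that the higher levels of the tower do not affect isomorphism classes.

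Several ingredients come from earlier work. Graded frames and display groups are due to Lau \cite{Lau}. Their animated version, the use of derived descent, and the idea of restoring surjectivity by passing to animated thickenings are from \cite{GM}. Lemma \ref{lifting} is a form of Zink's lifting argument. The filtration $F^\bullet$ and its interaction with Frobenius go back to Brun \cite{Bru}, and were developed for prismatic cohomology by Antieau--Krause--Nikolaus \cite{AKN1,AKN2}. For the complexes $\BZ_p(i)$, invariance under Nygaard completion is known from \cite{BMS,AMMN}. The counterexample uses Sulyma's syntomic form \cite{Sul} of a computation of Hesselholt--Madsen \cite{HM}.

\subsection*{Structure of the Paper}

Section \ref{review} recalls filtered rings and prismatic cohomology. Section \ref{nygaard} studies the filtration $F^\bullet$ and proves the estimate. Section \ref{displays} introduces frames, displays and higher Hodge filtrations. Section \ref{local} constructs the tower over semiperfectoid rings, and Section \ref{global} proves Theorems \ref{introC} and \ref{introA}. Section \ref{optimal} proves Theorem \ref{introB}. Appendix \ref{appendix} contains two arguments about the display group.

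\subsection*{Notations and Conventions}

\begin{itemize}
\renewcommand\labelitemi{--}
\item $p$ is a prime, $q$ is a power of $p$, and $\BZ_q=W(\BF_q)$.
\item Rings are animated commutative rings, over $\BZ_{(p)}$ unless they are explicit polynomial or monoid rings. Tensor products, quotients, completions and exterior powers are derived.
\item The exception is the pair $(S',I)$. It is an ordinary ring with an ideal, and $I^n$, $S=S'/I$ and $\gr_IS'$ have their ordinary meaning.
\item Prismatic constructions depend only on the $p$-completion $C^\wedge$ of a ring $C$, so we do not require rings to be complete.
\item $L\Omega^b_C=\wedge^bL_{C/\BZ}$, and $\LO^b_C$ is its $p$-completion.
\item A space is an $\infty$-groupoid. A complex, or a nonempty space, is \emph{$c$-connective} if $\pi_i$ vanishes for $i<c$.
\item $\Lambda=\BZ[1/p]$, and $x_+=\max(x,0)$.
\end{itemize}

\section{Review of Filtered Rings and Prisms}\label{review}

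\begin{dfn}
A \emph{filtered ring} $A$ is a graded $\BZ[t]$-algebra $\Rees(A)=\bigoplus_{i\in\BZ}\CN^iA\,t^{-i}$, with $\deg t=-1$, such that $t:\CN^{i+1}A\to\CN^iA$ is an isomorphism for $i<0$. We also write $A$ for the underlying ring $\CN^0A$. We put $\CR(A)=[\Spec\Rees(A)/\BG_m]$ and let $\tau:\Spec A\to\CR(A)$ be the locus $t\ne0$. We call $A$ \emph{Henselian} if $\pi_0A$ is Henselian along the kernel of $\pi_0A\to\pi_0\gr^0A$.
\end{dfn}

Filtrations coming from thickenings are written $F^\bullet$. Their Rees variable is $u$, and the corresponding degree is called the \emph{weight}. A \emph{bifiltered ring} is a filtered ring in graded $\BZ[u]$-algebras. For such an $A$, the filtered ring $A/F^n$ is the weight zero part of its reduction modulo $u^n$. For $n\ge1$, the map $\BZ[u]/u^{n+1}\to\BZ[u]/u^n$ is a graded square-zero extension. Hence
\[\Rees(A/F^{n+1})\to\Rees(A/F^n)\]
is functorially a square-zero extension by the $\Rees(A/F^1)$-module $\gr_F^n\Rees(A)$.

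A filtered ring is bifiltered by $F^n\CN^i=\CN^{\max(i,n)}$. This is defined first on filtered polynomial rings and then by animation. It gives the filtered rings $A/\CN^n$ and $\widehat A=\lim_nA/\CN^n$. The graded ring $\Rees(\widehat A)$ is the $t$-completion of $\Rees(A)$. The same construction defines $A/\CN^n$ for a bifiltered ring, compatibly with the quotients by $F^\bullet$. Being Henselian passes to square-zero extensions and to limits of towers of these. In particular, $A/\CN^n$ and $\widehat A$ are Henselian.

\begin{dfn}
A map of spaces $X\to Y$ is \emph{governed} by a family of complexes $K_y$ if its fiber over $y$ is, functorially in $y$, the space of null-homotopies of a point of $\Omega^\infty(K_y[1])$.
\end{dfn}

The obstruction to lifting $y$ then lies in $H^1(K_y)$. If it vanishes, the lifts form a torsor under $\Omega^\infty K_y$. So for $c\ge0$ the fibers are $c$-connective whenever the $K_y$ are. A limit of functorially governed maps is governed by the limit of the complexes.

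We turn to absolute prismatic cohomology $\prism_C$ and its Nygaard filtration. Put
\[E^j(C)=\gr^j_{\CN}\prism_C.\]

\begin{pro}[{\cite[Remark 5.5.8]{BL}}]\label{sen}
For every ring $C$, the $C$-module $E^j(C)$ has a finite functorial filtration whose graded pieces are $\LO^b_C[-b]$ for $0\le b\le j$ and $\LO^b_C[-b-1]$ for $0\le b<j$. In particular $E^0(C)=C^\wedge$.
\end{pro}

Indeed, the cited remark presents $E^j(C)$ as the fiber of a map from the $j$-th to the $(j-1)$-st step of the conjugate filtration on the diffracted Hodge complex.

A ring $C$ is \emph{semiperfectoid} if there is a map from a perfectoid ring $R$ to $C^\wedge$ that is surjective on $\pi_0$. A \emph{quasi-syntomic cover} is a $p$-completely faithfully flat map whose cotangent complex has $p$-complete Tor amplitude in $[-1,0]$. Recall that $C^{\syn}$ is obtained from the stack $C^{\CN}$ by gluing two open copies of $C^{\prism}$ \cite{Bha}.

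\begin{pro}[{\cite[\S6, especially Lemma 6.11.6 and Theorem 6.11.7]{GM}}]\label{stacks}
Every ring has a quasi-syntomic cover by a semiperfectoid ring, and torsors on $C^{\syn}$ satisfy quasi-syntomic descent in $C$. If $C$ is semiperfectoid, then:
\begin{enumerate}
\item $(\prism_C,\BI_C)$ is an animated prism, $\BI_C$ has a generator $d$, and $\CN^\bullet\prism_C$ is a $(p,d)$-complete filtered ring.
\item Frobenius refines to a graded map $\varphi:\Rees(\prism_C)\to\bigoplus_{i\in\BZ}\BI_C^{\otimes i}t^{-i}$, that is, to a morphism $\sigma:\Spec\prism_C\to\CR(\prism_C)$.
\item The diagram $C^{\prism}\rightrightarrows C^{\CN}$ is the $(p,d)$-completion of $\tau,\sigma:\Spec\prism_C\rightrightarrows\CR(\prism_C)$.
\end{enumerate}
\end{pro}

We also use the Hodge--Tate comparison \cite{BS,BL}. For $C$ semiperfectoid over $R$, the ring $\prism_C/d$ is a $C$-algebra through $\gr^0\varphi$. It has a functorial, $C$-linear, $p$-completely exhaustive filtration with graded pieces $\LO^b_{C/R}[-b]$, $b\ge0$.

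The image of $d$ in $\gr^0_{\CN}=C^\wedge$ is a unit multiple of $p$, as one sees over $R$. If $x$ comes from $\pi_0\CN^1\prism_C$, then $x^p\equiv\varphi(x)\equiv0$ modulo $(p,d)$. Therefore
\begin{equation}\label{nil}
\pi_0(\prism_C/(p,d))\to\pi_0(C/p)\ \text{ is surjective, with kernel killed by Frobenius.}
\end{equation}
In particular, the filtered ring $\prism_C$ is Henselian.

\begin{lem}\label{perfect}
Let $C$ be semiperfectoid and $B$ a perfect $\BF_p$-algebra. Every map $W(B)\to C^\wedge$ lifts uniquely to $\prism_C$, and the lift commutes with Frobenius. If $B\to B'$ is a map of perfect rings and $C'=C^\wedge\otimes_{W(B)}W(B')$, then
\[\CN^\bullet\prism_C\,\widehat\otimes_{W(B)}W(B')\cong\CN^\bullet\prism_{C'}.\]
\end{lem}

\begin{proof}
The cotangent complex of $W(B)$ vanishes modulo $p$. So the maps from $W(B)$ to $\prism_C$ and to $C^\wedge$ are the maps from $B$ to the two rings in \eqref{nil}. These agree because $B$ is perfect, and they commute with Frobenius. For the last assertion, note that $\LO^b$ commutes with the base change in question, both absolutely and relative to $R$. Apply Proposition \ref{sen} on the graded pieces, and the Hodge--Tate comparison on the underlying rings.
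\end{proof}

In particular, $\prism_C$ is a $\BZ_q$-algebra if $C$ is.

\section{Nygaard Filtration of Nilpotent Thickenings}\label{nygaard}

\begin{dfn}
Let $(T,F^\bullet)$ be a filtered ring, and put $\bar T=\gr^0_FT$.
\begin{itemize}
\item[(i)] $T$ is a \emph{thickening} if $F^nT=0$ for $n\gg0$. A \emph{cover} of $T$ is a quasi-syntomic cover $C$ of the underlying ring, filtered by $F^nT\otimes_TC$.
\item[(ii)] A connective graded complex is \emph{bounded} if each of its homotopy groups vanishes in large weights. We call $T$ bounded if $\Rees(T)$ is.
\item[(iii)] $T$ is \emph{thin} if it is semiperfectoid and $\pi_0F^nT=0$ for $n\ge1$.
\end{itemize}
\end{dfn}

The ring $S'$ with its $I$-adic filtration is a thickening. By the bar construction, a tensor product of bounded modules over a bounded ring is bounded.

\subsection{The Graded Pieces}

We will twice use cell attachments. Let $X\to Y$ be a map of graded rings that is surjective on $\pi_0$. Then $Y$ is the colimit of a sequence $X=X_0\to X_1\to\cdots$, where $X_{i+1}$ is obtained by attaching $(i+1)$-cells along homogeneous generators of the module $\pi_i\fib(X_i\to Y)$. Let $V_i$ be the free graded $\BZ_{(p)}$-module on these generators. For a finitely supported sequence $\ba=(a_i)$ of nonnegative integers, set
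\[W_{\ba}=\bigotimes_i\wedge^{a_i}(V_i[i]),\qquad|\ba|=\sum_ia_i.\]
We use the d\'ecalage isomorphisms $\mathrm{Sym}^a(M[1])=\wedge^a(M)[a]$ and $\wedge^a(M[1])=\Gamma^a(M)[a]$ \cite[\S25.2.4]{Lur}. They give the following.
\begin{itemize}
\item[(C1)] $X_i$ is built by extensions and filtered colimits from the modules $X\otimes W_{\ba}[|\ba|]$, with $\ba$ supported in $[0,i-1]$.
\item[(C2)] $\wedge^b(L_{Y/X}[-1])$ is built in the same way from the $Y\otimes W_{\ba}$ with $|\ba|=b$.
\item[(C3)] $\wedge^a(V_i[i])$ is $(i+a-1)$-connective for $i,a\ge1$.
\end{itemize}

For a filtered ring $T$, consider the $\Lambda$-graded ring
\[\widetilde T=\Rees(T)\otimes_{\BZ[u]}\BZ[u^{1/p^\infty}].\]
Let $E$ be one of the functors $\LO^b$ or $E^j$. A $\Lambda$-grading is a coaction of $\BZ[\Lambda]$, and $E$ commutes with $-\otimes\BZ[\Lambda^k]$ up to $p$-completion. So the value of $E$ on a graded ring is graded, in the $p$-complete sense. We denote the part of weight $w$ by a subscript, and put $F^nE(T)=E(\widetilde T)_n$, with transition maps $u$.

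\begin{lem}\label{Ffil}
We have $F^0E(T)=E(T)$, $\gr^n_FE(T)=E(\gr T)_n$ and $\gr^0_FE(T)=E(\bar T)$. For $w\in\Lambda$ we have $E(\widetilde T)_w=F^{\lceil w\rceil}E(T)$. If $T$ is bounded, then $\lim_nF^nE(T)=0$.
\end{lem}

\begin{proof}
The comparison maps come from $T\to\widetilde T\to\gr T\to\bar T$ and from powers of $u$. By Proposition \ref{sen} we may take $E=\LO^b$. Put $X=\Rees(T)$ and $M=L\Omega^b_{X/\BZ[u]}$. The cotangent complex of $\BZ[u^{1/p^\infty}]$ vanishes modulo $p$, so $E(\widetilde T)$ is the $p$-completion of $M\otimes_{\BZ[u]}\BZ[u^{1/p^\infty}]$. We have $M[1/u]=L\Omega_T^b[u^{\pm1}]$ and $M/u=L\Omega^b_{\gr T}$. The latter lies in weights $\ge0$, and its part of weight zero is $L\Omega^b_{\bar T}$. This proves the formulas.

For the last assertion it suffices to show that $M$ is bounded, since the $M_n$ then become arbitrarily connective. Put $X'=X\otimes_{\BZ[u]}X$, which is bounded, and note that $L_{X/\BZ[u]}=L_{X/X'}[-1]$. Attach cells for the map $X'\to X$. Suppose that $V_0,\dots,V_{i-1}$ are bounded. Only finitely many $\ba$ in (C1) contribute to a given degree, so the $i$-th stage is bounded, and we can take $V_i$ bounded. By (C3), only finitely many $\ba$ in (C2) contribute to a given degree. Hence $M$ is bounded.
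\end{proof}

\begin{lem}\label{descent}
Let $T$ be a thickening, and $T^\bullet$ the \v Cech nerve either of a cover or of $T\to\bar T$. Then $E(T)=\Tot E(T^\bullet)$ and $E(\gr T)_n=\Tot E(\gr T^\bullet)_n$.
\end{lem}

\begin{proof}
The ring $\gr T$ is a thickening for its weight filtration, and the part of weight $n$ is a retract. So it is enough to prove the first formula, for $E=\LO^b$. For covers it follows, modulo $p$, from flat descent \cite[Theorem 3.1]{BMS}, whose proof applies to animated rings.

For $T\to\bar T$, the cosimplicial object $L\Omega^b_{T^\bullet}$ has a finite filtration with graded pieces $L\Omega^{b-k}_T\otimes_TL\Omega^k_{T^\bullet/T}$. We claim that for any $T$-module $M$, the totalization of $M\otimes_TL\Omega^k_{T^\bullet/T}$ is $M$ if $k=0$ and zero otherwise. If $M$ is a $\bar T$-module, this holds because $\bar T\to\bar T\otimes_TT^\bullet$ is split. In general, $M$ has the finite filtration $M\otimes_TF^nT$, whose graded pieces are $\bar T$-modules.
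\end{proof}

The next estimate is the source of all our numerical bounds. Put
\[\rho(n)=p^{\lfloor n/(2p-1)\rfloor}.\]

\begin{pro}\label{estimate}
Let $I^m=0$ with $m\ge2$, and let $C=\gr_IS'$. Let $0\le j<h$ and $c\ge0$. Then $E^j(C)_n$ is $(c+1)$-connective for
\[n\ge\big(hm+c(m-1)\big)\,\rho(2h-2+c).\]
If $L_{C/\BZ}$ has $p$-complete Tor amplitude in $[-1,0]$, then $E^j(C)_n=0$ for $n\ge hm$.
\end{pro}

\begin{proof}
Put $e=m-1\ge1$, so that $C$ lies in weights $[0,e]$. Attach cells for $C\to S$. We claim that $V_i$ can be chosen in weights at most
\[w_i=(1+ie)\rho(i).\]
This holds for $i=0$, since the kernel of $C\to S$ is generated in weight one.

\emph{Step 1.} Assume the claim for the $V_i$ that occur in $W_{\ba}$. We show:
\begin{equation}\label{Wbound}
\text{if }\pi_DW_{\ba}\ne0,\text{ then }W_{\ba}\text{ lies in weights at most }(|\ba|+De)\rho(|\ba|+D).
\end{equation}
Write an integer $a$ as a sum of powers $p^{s_l}$, each power repeated according to the $p$-adic digit of $a$. The multinomial coefficient $a!/\prod(p^{s_l})!$ is prime to $p$, so $\wedge^a$ is a retract of $\bigotimes\wedge^{p^{s_l}}$. Thus $W_{\ba}$ is a retract of a tensor product of factors $\wedge^{p^s}(V_i[i])$, whose exponents $p^s$ add up to $|\ba|$.

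Such a factor is $\kappa$-connective, where $\kappa=0$ if $i=0$ and $\kappa=i+p^s-1$ otherwise. The numbers $\kappa$ therefore add up to at most $D$. The weights of the factor are at most
\[p^sw_i\le(p^s+\kappa e)\rho(p^s+\kappa).\]
This inequality is clear for $i=0$. For $i\ge1$ we have $p^s+\kappa=i+2p^s-1\ge i+s(2p-1)$, so that $p^s\rho(i)\le\rho(p^s+\kappa)$, and also $1+ie\le p^s+\kappa e$. Summing over the factors gives \eqref{Wbound}.

\emph{Step 2.} Let $i\ge1$ and assume the claim below $i$. Suppose that the piece $C\otimes W_{\ba}[a]$ of (C1), with $a=|\ba|$, contributes to $\pi_iX_i$. Then $a\ge1$ because $C$ is discrete, and $\pi_DW_{\ba}\ne0$ for some $D\le i-a$. The weights of this piece are at most
\[e+\big(a+(i-a)e\big)\rho(i)\le e+\big(1+(i-1)e\big)\rho(i)\le w_i.\]
Since $\pi_i\fib(X_i\to S)=\pi_iX_i$, the claim follows.

\emph{Step 3.} The module $L\Omega^b_C$ has a finite filtration with graded pieces $C_k\otimes_S\wedge^b(L_C\otimes_CS)$, $0\le k\le e$. There is a fiber sequence
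\[L_{S/C}[-1]\to L_C\otimes_CS\to L_S,\]
whose last term is connective of weight zero. By (C2) and \eqref{Wbound}, the group $\pi_DL\Omega^b_C$ lies in weights at most $e+(b+De)\rho(b+D)$.

Now apply Proposition \ref{sen}. As $p$-completion preserves connectivity, it suffices to consider $b\le h-1$ and $D\le h-1+c$. In this range $b+D\le2h-2+c$ and $e+b+De\le hm+ce-1$. This proves the first assertion.

Finally, $w_0=1$ and $w_1=m$, so $L_C\otimes_CS$ is $2$-connective in weights greater than $m$. Under the hypothesis on Tor amplitude it therefore vanishes modulo $p$ in these weights. Then $\LO^b_C$ lies in weights at most $e+bm\le hm-1$.
\end{proof}

A bound of the second kind already appears in \cite[\S2.2]{AKN2}. The point of the first is that it needs no hypothesis on the cotangent complex.

\subsection{Thin Rings}

Let $T$ be thin. Then $\pi_0\widetilde T=\pi_0T[u^{1/p^\infty}]$, so $\widetilde T$ is semiperfectoid. Its grading is encoded by the bar construction $\widetilde T[\Lambda^\bullet]$, a cosimplicial algebra over $\BZ[u^{1/p^\infty}][\Lambda^\bullet]$ whose structure maps are base changes. The $p$-completions of the base rings are Witt rings of perfect rings, so Lemma \ref{perfect} applies to this diagram. It makes $\CN^\bullet\prism_{\widetilde T}$ a $\Lambda$-graded $\BZ[u^{1/p^\infty}]$-algebra, in the $(p,d)$-complete sense, with $\prism_T$ in weight zero. It also shows that
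\begin{equation}\label{frob}
\varphi\text{ multiplies weights by }p,\qquad\varphi(u)=u^p.
\end{equation}

The parts of integral weight form a bifiltered ring. We denote its quotient by $F^n$ by $A_n(T)$, and put $A_\infty(T)=\lim_nA_n(T)$. These are $(p,d)$-complete filtered rings. For the trivially filtered ring $\bar T$, Lemma \ref{perfect} gives $A_n(\bar T)=\prism_{\bar T}$. So there are natural maps
\[\prism_T\to A_\infty(T)\to A_n(T)\to\prism_{\bar T}.\]

\begin{pro}\label{thin}
Let $T$ be thin and bounded.
\begin{enumerate}
\item We have $\gr^j_{\CN}A_n(T)=E^j(T)/F^n$. The map $\prism_T\to A_\infty(T)$ is an isomorphism on Nygaard completions.
\item The map $A_n(T)\to\prism_{\bar T}$ is an isomorphism of underlying rings for $1\le n\le p$, and of filtered rings for $n=1$.
\item Frobenius induces morphisms $s_n:\Spec A_{pn}(T)\to\CR(A_n(T))$, compatible with each other and with the morphisms $\sigma$ for $\prism_T$ and $\prism_{\bar T}$.
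\end{enumerate}
\end{pro}

\begin{proof}
Part (1) is Lemma \ref{Ffil}, and (3) follows from \eqref{frob}. For (2), use the Hodge--Tate comparison for $\widetilde T$. The structure map $\widetilde T\to\prism_{\widetilde T}/d$ is induced by $\varphi$. By \eqref{frob} it multiplies weights by $p$ and sends $u^{n/p}$ to $u^n$. So $A_n(T)/d$ has an exhaustive filtration whose graded pieces are the parts of weight zero of $(\LO^b_{\widetilde T/R}/u^{n/p})[-b]$. The computation in Lemma \ref{Ffil} works equally relative to $R$. It identifies these pieces with $\LO^b_{\bar T/R}[-b]$ when $\lceil n/p\rceil=1$. Thus the map is an isomorphism modulo $d$, and hence an isomorphism. For $n=1$ it is also an isomorphism on $\gr_{\CN}$, by (1).
\end{proof}

In particular, all $A_n(T)$ with $n\le\infty$ are Henselian.

\section{Prismatic Higher \texorpdfstring{$(G,\mu)$}{(G,mu)}-Displays}\label{displays}

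A \emph{display datum} is a smooth affine group scheme $G$ over $\BZ_p$ together with a cocharacter $\mu$ of $G_{\BZ_q}$. We fix one, and an integer $h\ge1$ such that $\mu$ is $h$-bounded. From now on, rings are $\BZ_q$-algebras.

\subsection{Banal Objects}

Conjugation by $\mu^{-1}$ grades the coordinate ring of $G_{\BZ_q}$. For a filtered ring $A$, the \emph{display group} $G^\mu(A)$ is the space of graded $\BZ_q$-algebra maps from this ring to $\Rees(A)$. It is the automorphism group of the $G$-torsor $\CP_\mu$ on $\CR(A)$ induced by $\mu$; this fixes our sign convention. We denote by
\[\Fil(A)=B\big(G^\mu(A)\big),\qquad\Tors(A)=B\big(G(A)\big)\]
the connected spaces of torsors on $\CR(A)$ isomorphic to $\CP_\mu$, and of trivial torsors on $\Spec A$. Pullback gives $\tau^*:\Fil(A)\to\Tors(A)$.

\begin{lem}\label{linear}
Let $A'\to A$ be a map of filtered rings such that $\Rees(A')\to\Rees(A)$ is a square-zero extension by a connective graded module $M$. For $\CP\in\Fil(A)$ with adjoint bundle $\Fg_{\CP}$, put
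\[Q=(\Fg_{\CP}\otimes M)_0,\qquad Q'=(\Fg_{\CP}\otimes M[1/t])_0.\]
Then the maps
\[\Fil(A')\to\Fil(A),\qquad\Tors(A')\to\Tors(A),\qquad\Fil(A')\to\Fil(A)\times_{\Tors(A)}\Tors(A')\]
are functorially governed by $Q[1]$, $Q'[1]$ and $\cofib(Q\to Q')$, respectively. Both $\Fil$ and $\Tors$ commute with limits of towers of such extensions.
\end{lem}

\begin{proof}
The tangent complex of $BG$ is the adjoint bundle shifted by one, and cohomology on $\CR(A)$ is the part of degree zero. So lifts of torsors are governed by $Q[1]$ and $Q'[1]$. Since $Q$ and $Q'$ are connective, the spaces of lifts are connected, and all lifts lie in $\Fil(A')$ and $\Tors(A')$. The third map is then governed by $\fib(Q[1]\to Q'[1])=\cofib(Q\to Q')$. For the last assertion, $G^\mu$ and $G$ commute with limits because $G$ is affine, and their transition maps are surjective on $\pi_0$.
\end{proof}

The following proposition, proved in Appendix \ref{appendix}, says that a filtration of type $\mu$ on a given torsor is determined modulo $\CN^h$.

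\begin{pro}\label{schubert}
If $A$ is Henselian, then $\Fil(A)=\Fil(A/\CN^h)\times_{\Tors(A/\CN^h)}\Tors(A)$.
\end{pro}

\begin{dfn}
A \emph{frame} is a Henselian filtered ring $A$ with a $\BZ_p$-morphism $\sigma:\Spec A\to\CR(A)$ along which the tautological line bundle becomes trivial. Its \emph{constant} is $d=\sigma^*t$, which is defined up to a unit. The space $\Disp(A)$ of \emph{banal displays} is the equalizer of $\sigma^*,\tau^*:\Fil(A)\rightrightarrows\Tors(A)$.
\end{dfn}

So $\Disp(A)$ is the quotient of $G(A)$ by the twisted conjugation action of $G^\mu(A)$, as in \cite{Lau,HP}. The filtered rings $\prism_C$ and $A_n(T)$, $n\le\infty$, are frames by Propositions \ref{stacks} and \ref{thin}.

\begin{lem}[Lifting Lemma]\label{lifting}
Let $A'\to A$ be a morphism of frames. Assume that both frame structures, and their compatibility, are induced by one morphism $s:\Spec A'\to\CR(A)$. Then the square
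\[\begin{tikzcd}
\Disp(A')\arrow[r]\arrow[d]&\Fil(A'/\CN^h)\arrow[d]\\
\Disp(A)\arrow[r]&\Fil(A/\CN^h)\times_{\Tors(A/\CN^h)}\Tors(A'/\CN^h)
\end{tikzcd}\]
is cartesian. The bottom map sends a display with underlying torsor $\CP$ to the reductions of $\CP$ and $s^*\CP$.
\end{lem}

\begin{proof}
Put $Y=\Fil(A)\times_{\Tors(A)}\Tors(A')$, and consider
\[\Fil(A')\to Y\to\Fil(A)\times\Tors(A').\]
Pull this back along the graph of $s^*:\Fil(A)\to\Tors(A')$. The pullback of $\Fil(A')$ classifies $\CP'$ with an isomorphism $\tau^*\CP'\cong s^*(\CP'_A)=\sigma^*\CP'$, so it is $\Disp(A')$. The pullback of $Y$ classifies $\CP$ with an isomorphism $\tau^*\CP\cong(s^*\CP)_A=\sigma^*\CP$, so it is $\Disp(A)$. Hence $\Disp(A')=\Fil(A')\times_Y\Disp(A)$. By Proposition \ref{schubert} for $A$ and $A'$, the map $\Fil(A')\to Y$ is the base change of the right vertical map along $\Tors(A')\to\Tors(A'/\CN^h)$.
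\end{proof}

\begin{cor}\label{completion}
Let $A$ be a frame whose underlying ring is complete for its constant $d$. Then $\widehat A$ is naturally a frame, and $\Disp(A)\to\Disp(\widehat A)$ is an equivalence.
\end{cor}

\begin{proof}
The morphism $\sigma$ is given by an invertible module $L$ with a map $d:L\to A$, and a graded $\BZ[t]$-algebra map $\Rees(A)\to\bigoplus_{i\in\BZ}L^{\otimes i}t^{-i}$. The target is $t$-complete as a graded ring, because $A$ is $d$-complete. So $\sigma$ factors canonically through a morphism $s:\Spec A\to\CR(\widehat A)$. Apply Lemma \ref{lifting} to $A\to\widehat A$. The right vertical map is an equivalence, since $A/\CN^h=\widehat A/\CN^h$.
\end{proof}

\subsection{The Stack}

For any ring $C$ there is the Hodge point $B\BG_m\times\Spf C\to C^{\CN}$. For semiperfectoid $C$ it is given by $\Rees(\prism_C)\to\gr^0_{\CN}\prism_C$. A $G$-torsor has \emph{type $\mu$} if its restriction to $B\BG_m\times\Spec\pi_0(C/p)$ is isomorphic to $\CP_\mu$ \'etale locally on $\pi_0(C/p)$. It is \emph{banal} if such an isomorphism exists globally.

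\begin{dfn}
We let $\CB(C)$ be the space of $G$-torsors of type $\mu$ on $C^{\syn}$. For semiperfectoid $C$, we let $\SH(C)$ be the space of $G$-torsors of type $\mu$ on the $p$-completion of $\CR(\prism_C/\CN^h)$, and $\ST(C)$ the space of $G$-torsors on $\Spf(\prism_C/\CN^h)$. An object of $\ST(C)$ is banal if it is trivial over $\pi_0(C/p)$.
\end{dfn}

The functor $\CB$ is a quasi-syntomic sheaf. So are $\SH$ and $\ST$: use flat descent modulo $\CN^1$, and then deformation theory and descent for $E^j$ to pass from $\CN^j$ to $\CN^{j+1}$. They therefore extend uniquely to sheaves on all rings. Restriction gives maps
\[\CB\xrightarrow{\ \FH\ }\SH\xrightarrow{\ \tau^*\ }\ST,\qquad\CE=\tau^*\circ\FH.\]

\begin{dfn}
A \emph{higher Hodge filtration} on an object of $\ST(C)$ is a point of the fiber of $\SH(C)\to\ST(C)$ over it. For $\CD\in\CB(S)$, we let $\Def_{\CD}(S')$ be the fiber of $\CB(S')\to\CB(S)$ over $\CD$. For a lift $\CE'\in\ST(S')$ of $\CE(\CD)$, we let $\Lift(\FH(\CD),\CE')$ be the space of higher Hodge filtrations on $\CE'$ together with an identification of their reduction with $\FH(\CD)$.
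\end{dfn}

The next statement is familiar from \cite{Lau,HP,GM}. Appendix \ref{appendix} gives a proof for arbitrary $\mu$.

\begin{pro}\label{banal}
For semiperfectoid $C$, the banal objects of $\CB(C)$, $\SH(C)$ and $\ST(C)$ form the spaces $\Disp(\prism_C)$, $\Fil(\prism_C/\CN^h)$ and $\Tors(\prism_C/\CN^h)$. Every lift of a banal object along a nilpotent thickening is banal.
\end{pro}

\begin{rmk}\label{deRham}
It follows that on quasi-syntomic rings $\CB$ is the sheafification of $[G(\prism):G^\mu(\prism)]$, which is how the stack is defined in \cite{HP}. For $h=1$ we have $G^\mu(\prism_C/\CN^1)=P_\mu(C^\wedge)$, so a higher Hodge filtration is a reduction to $P_\mu$. For $h\le p$, the quotient $\prism/\CN^h$ is the $p$-completed derived de Rham complex modulo the $h$-th step of its Hodge filtration \cite[\S5.5]{BL}. We will not use this last fact.
\end{rmk}

\section{Deformation Theory over Semiperfectoid Rings}\label{local}

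Let $T$ be a semiperfectoid thickening, and $T^\bullet$ the \v Cech nerve of $T\to\bar T$ in filtered rings. Each $T^k$ is bounded. It is also thin: the map $\Rees(T)\to\bar T[u]$ is surjective on $\pi_0$, so $\pi_0\Rees(T^k)=\pi_0\bar T[u]$. Moreover $\gr^0_FT^\bullet$ is constant with value $\bar T$.

\begin{dfn}
The spaces of displays, higher Hodge filtrations and torsors \emph{of level $n$} are
\begin{gather*}
\CB_n(T)=\Tot\Disp\big(A_n(T^\bullet)\big),\\
\SH_n(T)=\Tot\Fil\big(A_n(T^\bullet)/\CN^h\big),\qquad
\ST_n(T)=\Tot\Tors\big(A_n(T^\bullet)/\CN^h\big).
\end{gather*}
\end{dfn}

By Proposition \ref{thin}(2), the objects of level one are the banal objects over $\bar T$.

\begin{pro}\label{converge}
The limits over $n$ of $\CB_n(T)$, $\SH_n(T)$ and $\ST_n(T)$ are the spaces of banal objects of $\CB(T)$, $\SH(T)$ and $\ST(T)$.
\end{pro}

\begin{proof}
Let $X$ be $\Fil$ or $\Tors$. We first show that
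\begin{equation}\label{cech}
X(\prism_T/\CN^j)\cong\Tot X(\prism_{T^\bullet}/\CN^j)\qquad(j\ge1).
\end{equation}
For $j=1$ the rings are $T^\wedge$ and $(T^\bullet)^\wedge$, with trivial Nygaard filtration. We prove the analogous statement for the completion of $T/F^n\to(T/F^n)\otimes_TT^\bullet$, by induction on $n$. For $n=1$ this augmented cosimplicial ring is split. The passage from $n$ to $n+1$ follows from Lemma \ref{linear}, because $\gr^n_FT\to\gr^n_FT\otimes_TT^\bullet$ is split. For large $n$ we obtain the case $j=1$. In passing from $j$ to $j+1$, Lemma \ref{linear} shows that the fibers on the two sides are governed by corresponding finite sums of copies of $E^j(T)[1]$ and $\Tot E^j(T^\bullet)[1]$. These agree by Lemma \ref{descent}, which proves \eqref{cech}.

Take the limit over $j$, and then the equalizer. This gives $\Disp(\widehat\prism_T)=\Tot\Disp(\widehat\prism_{T^\bullet})$. By Proposition \ref{thin}(1), the frames $\prism_{T^k}$ and $A_\infty(T^k)$ have the same Nygaard completion. Corollary \ref{completion} and Lemma \ref{linear} now give
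\[\Disp(\prism_T)=\Tot\Disp(\widehat\prism_{T^\bullet})=\Tot\Disp\big(A_\infty(T^\bullet)\big)=\lim_n\CB_n(T).\]
The other two cases follow from \eqref{cech} with $j=h$, since $\prism_{T^k}/\CN^h=\lim_nA_n(T^k)/\CN^h$. We conclude by Proposition \ref{banal}.
\end{proof}

Now fix a banal display $\CD$ over $\bar T$. Let $\sB_n(T)$, $\sH_n(T)$ and $\sT_n(T)$ be the spaces of lifts to level $n$ of $\CD$, $\FH(\CD)$ and $\CE(\CD)$. Let $\Fg(\CD)$ be the adjoint bundle of $\CE(\CD)$, restricted to $\bar T^\wedge$. The adjoint bundle of $\CD$ at the Hodge point is graded, and we denote by $\Fg_a(\CD)$ the summand that is a form of $\Fg_a$. These are finite projective $\bar T^\wedge$-modules, and their definition makes sense for any display over any ring.

\begin{pro}\label{localtower}
The following hold functorially in $T$, $\CD$ and the display datum.
\begin{enumerate}
\item For $n\le n'\le pn$ there is a map $\BD:\sB_n(T)\to\sT_{n'}(T)$, and
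\[\sB_{n'}(T)=\sB_n(T)\times_{\sH_n(T)\times_{\sT_n(T)}\sT_{n'}(T)}\sH_{n'}(T).\]
\item The map $\sH_{n+1}(T)\to\sH_n(T)\times_{\sT_n(T)}\sT_{n+1}(T)$ is governed by a complex $K_n(T)$ that has a finite filtration with graded pieces
\[\Fg_a(\CD)\otimes E^j(\gr T)_n\qquad(0\le j<a\le h).\]
\item The map $\sT_{n+1}(T)\to\sT_n(T)$ is governed by a complex $K'_n(T)$ that has a finite filtration with graded pieces $\Fg(\CD)\otimes E^j(\gr T)_n[1]$, $0\le j<h$.
\end{enumerate}
\end{pro}

\begin{proof}
By Proposition \ref{thin}(3), Lemma \ref{lifting} applies to $A_{n'}(T^k)\to A_n(T^k)$. Totalizing and taking fibers gives (1).

For (2) and (3), apply Lemma \ref{linear} to $A_{n+1}(T^k)/\CN^h\to A_n(T^k)/\CN^h$. The module $M$ is a module over $\Rees(\prism_{\bar T}/\CN^h)$, so the governing complexes involve only the adjoint bundle $\Fg_{\CP}$ of $\FH(\CD)$. The graded module $M/t$ lies in degrees $0\le j<h$, where it equals $E^j(\gr T^k)_n$ by Lemma \ref{Ffil}. The Nygaard filtration on $M_0$ gives the asserted filtration of $Q'$.

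Next, filter $\cofib(Q\to Q')$ by the order of the pole along $t=0$. The graded pieces are $(\Fg_{\CP}\otimes M/t)_{-b}$ for $b\ge1$. Filter $M/t$ by its submodules in degrees $\ge j$. The subquotients are modules over the Hodge point, where $\Fg_a(\CD)$ sits in degree $-a$. So we obtain the pieces $\Fg_{j+b}(\CD)\otimes E^j(\gr T^k)_n$, and these vanish unless $j+b\le h$. Now totalize and use Lemma \ref{descent}.
\end{proof}

\section{Passing to General Thickenings}\label{global}

Let $S'$ be any ordinary $\BZ_q$-algebra and $I$ an ideal with $I^m=0$, $m\ge2$. Give $S'$ the $I$-adic filtration, and let $\CD\in\CB(S)$. Let $\CU$ be the category of semiperfectoid thickenings $T$ under $S'$ for which $\CD$ becomes banal over $\bar T$. It contains a cover $C^0$ of $S'$: first lift an \'etale cover over which $\CD$ is banal, then take a semiperfectoid cover. Let $C^\bullet$ be its \v Cech nerve.

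If a functor $X$ on $\CU$ satisfies descent for covers, then
\begin{equation}\label{unfold}
\lim_{T\in\CU}X(T)=\Tot\lim_{T\in\CU}X(T\otimes_{S'}C^\bullet)=\Tot X(C^\bullet).
\end{equation}
The second equality holds because $T\mapsto T\otimes_{S'}C^k$ is left adjoint to the forgetful functor $\CU_{C^k/}\to\CU$. By Lemma \ref{descent}, this applies to $K_n$ and $K'_n$. By Proposition \ref{localtower} and induction on $n$, it applies to $\sT_n$, $\sH_n$ and $\sB_n$. We denote the limits of these five functors over $\CU$ by the same symbols, without argument. A subscript $\infty$ denotes the limit over $n$.

\begin{thm}\label{tower}
Let $\mu$ be $h$-bounded. The following hold naturally in $(S',I,\CD)$ and in the display datum.
\begin{enumerate}
\item The spaces $\sB_1$, $\sH_1$ and $\sT_1$ are contractible. The spaces $\sB_\infty$, $\sH_\infty$ and $\sT_\infty$ classify the lifts to $S'$ of $\CD$, $\FH(\CD)$ and $\CE(\CD)$. In particular $\sB_\infty=\Def_{\CD}(S')$.
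\item For $n\le n'\le pn$ there is a cartesian square
\[\begin{tikzcd}[column sep=large]
\sB_{n'}\arrow[r,"\FH"]\arrow[d]&\sH_{n'}\arrow[d]\\
\sB_n\arrow[r,"{(\FH,\BD)}"]&\sH_n\times_{\sT_n}\sT_{n'}.
\end{tikzcd}\]
\item For $n'=n+1$, both vertical maps are governed by $K_n$, and $\sT_{n+1}\to\sT_n$ is governed by $K'_n$. These complexes have finite filtrations with graded pieces
\[\Fg_a(\CD)\otimes E^j(\gr_IS')_n\ \ (0\le j<a\le h),\qquad\Fg(\CD)\otimes E^j(\gr_IS')_n[1]\ \ (0\le j<h),\]
respectively.
\item The map $\Def_{\CD}(S')\to\sB_n$ is bijective on $\pi_0$ for $n\ge hm\,\rho(2h-2)$. In particular this holds for $n=p^r$ with $r=\lceil\log_p(hm)\rceil+\lfloor\frac{2h-2}{2p-1}\rfloor$. If the cotangent complex of $\gr_IS'$ has $p$-complete Tor amplitude in $[-1,0]$, the map is an equivalence for $n\ge hm$.
\end{enumerate}
\end{thm}

\begin{proof}
By Propositions \ref{converge} and \ref{banal}, the space $\lim_n\sB_n(T)$ is the fiber of $\CB(T)\to\CB(\bar T)$ over $\CD$, for each $T\in\CU$. Since $\CB$ is a quasi-syntomic sheaf, \eqref{unfold} gives $\sB_\infty=\Def_{\CD}(S')$. The same argument applies to $\SH$ and $\ST$, and proves (1).

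Parts (2) and (3) are the limit of Proposition \ref{localtower} over $\CU$. The graded pieces are computed by \eqref{unfold} and Lemma \ref{descent}, using that $\Fg_a(\CD)$ and $\Fg(\CD)$ are finite projective over $S^\wedge$.

For (4), Proposition \ref{estimate} shows that $K_k$ is $1$-connective, respectively zero, for all $k\ge n$. So the maps $\sB_{k+1}\to\sB_k$ have connected, respectively contractible, fibers. By the Milnor sequence, so does $\sB_\infty\to\sB_n$.
\end{proof}

\begin{cor}\label{changegroup}
A morphism of display data that is an isomorphism on $\Fg_a$ for every $a>0$ induces equivalences on the spaces $\Def_{\CD}(S')$ and $\Lift(\FH(\CD),\CE')$. If $\Fg_a=0$ for all $a>0$, these spaces are contractible.
\end{cor}

\begin{proof}
The second space is a fiber of $\sH_\infty\to\sT_\infty$. So both are limits of towers that start at a point and are governed by the $K_n$.
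\end{proof}

The case $n=1$, $n'=p$ of Theorem \ref{tower}(2) gives a point $\BD(\CD)\in\sT_p$. It depends only on the restriction of $\CD$ to $S^{\prism}$, that is, on the prismatic crystal of $\CD$. Indeed, $A_p(T^k)=\prism_{\bar T}$ as rings by Proposition \ref{thin}(2). So $s_1^*\CP=\sigma^*\CP$, which the display identifies with $\tau^*\CP$, and $\BD(\CD)$ is the base change of $\tau^*\CP$ along $\prism_{\bar T}\to A_p(T^k)/\CN^h$.

\begin{dfn}
An \emph{evaluation of $\CD$ on $S'$} is a point of the fiber $\mathsf E$ of $\sT_\infty\to\sT_p$ over $\BD(\CD)$.
\end{dfn}

An evaluation is in particular a lift of $\CE(\CD)$ to $S'$. For every deformation $\CD'$, the torsor $\CE(\CD')$ is naturally an evaluation.

\begin{thm}\label{onestep}
Assume that $\mu$ is $h$-bounded, and let $c\ge0$ satisfy $hm+c(m-1)\le p$.
\begin{enumerate}
\item The space $\mathsf E$ is $(c+2)$-connective. In particular an evaluation $\CE'$ exists, and any two evaluations are related by an isomorphism that is unique up to homotopy.
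\item The assignment $\CD'\mapsto\FH(\CD')$ induces a natural equivalence
\[\tau_{\le c}\Def_{\CD}(S')\simeq\tau_{\le c}\Lift(\FH(\CD),\CE').\]
In particular it is a bijection on isomorphism classes whenever $hm\le p$.
\end{enumerate}
\end{thm}

\begin{proof}
We have $2h-2+c<p$, so $\rho(2h-2+c)=1$. By Proposition \ref{estimate}, for $n\ge p$ the complex $K_n$ is $(c+1)$-connective and $K_n'$ is $(c+2)$-connective. By Theorem \ref{tower}(3) and the Milnor sequence, $\sT_\infty\to\sT_p$ has $(c+2)$-connective fibers. This proves (1). In the same way, $\sB_\infty\to\sB_p$ and $\sH_\infty\to\sH_p$ have $(c+1)$-connective fibers.

By Theorem \ref{tower}(2), the space $\sB_p$ is the fiber of $\sH_p\to\sT_p$ over $\BD(\CD)$. Put
\[Y=\sH_\infty\times_{\sT_\infty}\mathsf E=\sH_\infty\times_{\sH_p}\sB_p.\]
The map $\FH$ gives $\sB_\infty\to Y\to\sB_p$. The second arrow and the composite have $(c+1)$-connective fibers, so they are equivalences on $c$-truncations. Hence so is the first arrow.

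Finally, $\Lift(\FH(\CD),\CE')$ is the fiber of $Y\to\mathsf E$ over $\CE'$. The fibers of its map to $Y$ are path spaces in $\mathsf E$, which are $(c+1)$-connective. So this map is also an equivalence on $c$-truncations.
\end{proof}

\begin{rmk}
Suppose that $S'$ and $S$ are quasi-regular semiperfectoid, that $\CD$ is banal and that $hm\le p$. The rings $A'=\prism_{S'}/\CN^h$ and $A=\prism_S/\CN^h$ are then discrete. After compatible trivializations of $\FH(\CD)$ and $\CE'$, the theorem identifies the isomorphism classes of deformations with
\[\big(G(A')\times_{G(A)}G^\mu(A)\big)/G^\mu(A').\]
For $h=1$ this is the set $\big(G(S')\times_{G(S)}P_\mu(S)\big)/P_\mu(S')$ of \cite[Proposition 7.5]{HP}.
\end{rmk}

\begin{rmk}
If $m=2$ and $2\le h\le p/2$, then $p$ is odd and we may take $c=1$. For a first-order thickening of quasi-syntomic rings, both sides of Theorem \ref{onestep}(2) are ordinary groupoids before truncation. In this case we obtain an equivalence of groupoids.
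\end{rmk}

\section{Optimality of the Bound}\label{optimal}

Let $h\ge1$ and $m\ge2$. Take $G=\GL_2$, $\mu(z)=\mathrm{diag}(1,z^h)$, $S'=\BF_p[x]/x^m$ and $I=(x)$. The vector bundle $\CD=\CO\oplus\CO\{-h\}$ on $\BF_p^{\syn}$ is a display of type $\mu$. Let $\CE'$ be the base change of $\CE(\CD)$ along $\BF_p\to S'$. It underlies the constant deformation, so it is the only possible value of a crystal in a theorem of Grothendieck--Messing type.

We need two computations. For the compatibility of the second with gradings, see \cite[\S2.2]{AKN2}.

\begin{pro}[{\cite[Theorem 1.1 and \S3]{Sul}}]\label{sulyma}\leavevmode
\begin{enumerate}
\item The fiber of $\BZ_p(h)(S')\to\BZ_p(h)(\BF_p)$ is $\big(\BW_{hm}(\BF_p)/V_m\BW_h(\BF_p)\big)[-1]$, where $\BW$ denotes big Witt vectors.
\item For $n\ge1$, the part of weight $n$ of $\CN^i\prism_{S'}$ is the complex
\[p^{(i-\lfloor n/m\rfloor)_+}\BZ_p\longrightarrow p^{(i-\lceil n/m\rceil)_+}\BZ_p\]
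in cohomological degrees $0$ and $1$. The differential is multiplication by $n$ if $m\nmid n$, and by $m$ if $m\mid n$. The transition maps in $i$ are the inclusions.
\end{enumerate}
\end{pro}

\begin{thm}\label{sharp}
Put $X=\pi_0\Def_{\CD}(S')$ and $Y=\pi_0\Lift(\FH(\CD),\CE')$.
\begin{enumerate}
\item If $hm>p$, there is no $\mathrm{Aut}(\CD)$-equivariant bijection between $X$ and $Y$.
\item If $(h-1)m\ge p$, then $\#X<\#Y$.
\item The map $X\to\pi_0\sB_n$ is not injective for any $n<hm$.
\end{enumerate}
\end{thm}

\begin{proof}
By Corollary \ref{changegroup}, we may compute $X$ and $Y$ using the subgroup
\[H=\begin{pmatrix}1&*\\0&*\end{pmatrix}=\BG_a\rtimes\BG_m.\]
By the same corollary for $\BG_m$, the line bundle $\CO\{-h\}$ has a contractible space of deformations. So a deformation of $\CD$ is an extension of $\CO\{-h\}$ by $\CO$ over $S'^{\,\syn}$, with a splitting over $\BF_p^{\syn}$. The cohomology of $\CO\{h\}$ is $\BZ_p(h)$, and Proposition \ref{sulyma} gives
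\[X=\BW_{hm}(\BF_p)/V_m\BW_h(\BF_p),\qquad\#X=p^{h(m-1)}.\]

For a filtered ring $A$ we have $H(A)/H^\mu(A)=A/\CN^h$. So the higher Hodge filtrations on the split torsor form the sheaf $\prism/\CN^h$; the Breuil--Kisin twist can be trivialized over $\BF_p$. Hence
\[Y=H^0\fib\big(\prism_{S'}/\CN^h\to\prism_{\BF_p}/\CN^h\big)=\bigoplus_{1\le n<hm}Y_n.\]
By Proposition \ref{sulyma}, the summand $Y_n$ is cyclic of order
\[p^{\min(v_p(n)+1,\;h-\lfloor n/m\rfloor)}\ \text{ if }m\nmid n,\qquad p^{\min(v_p(m),\;h-n/m)}\ \text{ if }m\mid n.\]
There are $h(m-1)$ summands of the first kind, and each is nonzero. So either $\#Y>\#X$, or $Y$ is killed by $p$.

Suppose that $(h-1)m\ge p$, so that $h\ge2$. If $m=p$, then $Y_m\ne0$. Otherwise $m\nmid p$ and $\lfloor p/m\rfloor\le h-2$, so $Y_p$ has order $p^2$. This proves (2).

For (1) we may now assume that $(h-1)m<p<hm$ and that $Y$ is killed by $p$. In particular $m\nmid p$. Identify $\BW_{hm}(\BF_p)$ with the multiplicative group $1+z\BF_p[z]/z^{hm+1}$, on which $V_m$ is given by $f(z)\mapsto f(z^m)$. The element $(1+z)^p=1+z^p$ is not in the image of $V_m$, so $X$ is not killed by $p$. A unit $\lambda\in\BZ_p^\times$, viewed as an automorphism of the summand $\CO\{-h\}$, acts on both $X$ and $Y$ by $\lambda^{-1}$. Thus $1+p$ acts trivially on $Y$ and nontrivially on $X$. This proves (1).

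For (3), note that $\gr_IS'=S'$. By Proposition \ref{sulyma}, each $K_n$ lies in cohomological degrees $0$ and $1$, so each $\sB_n$ is discrete. Moreover $K_{hm-1}=\BF_p$, and $K_n=0$ for $n\ge hm$. So the fiber of $X=\sB_{hm}\to\sB_{hm-1}$ through the constant deformation has $p$ elements.
\end{proof}

\begin{cor}
For every prime $p$ and every $h\ge2$, the conclusion of Theorem \ref{introA} fails for some thickening with nilpotent divided powers.
\end{cor}

\begin{proof}
The ideal $(x)\subset\BF_p[x]/x^p$ has nilpotent divided powers, with $\gamma_n=0$ for $n\ge p$. Apply Theorem \ref{sharp}(2) with $m=p$.
\end{proof}

\appendix

\section{The Display Group of a Filtered Ring}\label{appendix}

Let $P=P_\mu$ and $U=U_{\mu^{-1}}$ be the smooth subgroups of $G_{\BZ_q}$ attached to $\mu$, with Lie algebras $\bigoplus_{a\le0}\Fg_a$ and $\bigoplus_{a>0}\Fg_a$. Multiplication identifies $U\times P$ with a $\BG_m$-stable affine open subscheme $\Omega\subset G_{\BZ_q}$ \cite[Proposition 2.1.8]{CGP}. The coordinate ring of $P$ lies in degrees $\le0$. The scheme $U$ is equivariantly isomorphic to its Lie algebra \cite[Lemma 6.1.1]{Lau}, so its coordinate ring is polynomial on generators of degrees $a_i\in[1,h]$.

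\begin{proof}[Proof of Proposition \ref{schubert}]
Put $B=A/\CN^h$. For $Z=P$, $U$, $\Omega$ or $G$, define $Z^\mu(A)$ by graded maps, as for $G$. We claim that
\begin{equation}\label{groups}
Z^\mu(A)=Z^\mu(B)\times_{Z(B)}Z(A).
\end{equation}
The map $\Rees(A)\to A[t^{\pm1}]$ is an isomorphism in degrees $\le0$. So $P^\mu(A)=P(A)$, and likewise for $B$, which settles $Z=P$. For $Z=U$ we have $U^\mu(A)=\prod_i\Omega^\infty\CN^{a_i}A$, and \eqref{groups} holds because $A/\CN^{a_i}=B/\CN^{a_i}$. This also settles $Z=\Omega$.

Let $g\in G^\mu(A)$. The inverse image under $g$ of the complement of $\Omega$ is defined by a homogeneous ideal $\mathfrak b\subset\pi_0\Rees(A)$. The restriction of $g$ along $\Rees(A)\to\gr^0A$ is fixed by $\BG_m$, so it lands in $P\subset\Omega$. Hence $\mathfrak b_0$ generates the unit ideal of $\pi_0\gr^0A$. As $A$ is Henselian, $\mathfrak b_0$ contains a unit. Thus $G^\mu(A)=\Omega^\mu(A)$, and likewise for $B$. The kernel of $\pi_0A\to\pi_0B$ lies in the Jacobson radical, so a point of $G(A)$ whose image lies in $\Omega(B)$ lies in $\Omega(A)$. This gives \eqref{groups} for $G$.

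Finally, $G(A)\to G(B)$ is surjective on $\pi_0$, because $G$ is smooth and affine and this kernel is Henselian. So the fiber product in the proposition is connected. Its loop group is $G^\mu(A)$ by \eqref{groups}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{banal}]
Let $A$ be $\prism_C$ or $\prism_C/\CN^h$. Since $G$ is affine and each $\CN^iA$ is complete, the automorphism group of $\CP_\mu$ on the formal completion of $\CR(A)$ is $G^\mu(A)$. Likewise that of the trivial torsor on $\Spf A$ is $G(A)$. In view of Proposition \ref{stacks}, the assertions for $\CB$ and $\SH$ reduce to showing that a banal torsor $\CP$ on the completion of $\CR(A)$ is isomorphic to $\CP_\mu$.

The sheaf $Z$ of isomorphisms from $\CP_\mu$ to $\CP$ is relatively smooth and affine. Taking the part of degree zero is exact, so sections of $Z$ lift along square-zero extensions of graded rings. By finite presentation they lift along homogeneous nil ideals. By completeness and Postnikov towers, it therefore suffices to find a section over the graded ring $R=\pi_0(\Rees(A)/(p,d))$.

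For $x\in R_i$ with $i>0$, the element $t^ix$ is nilpotent by \eqref{nil}, and so is $tx$. We may therefore divide $R$ by the ideal generated by $tR_{>0}$. After this, $R_0=\pi_0(C/p)$ and $R=R_{\le0}\times_{R_0}R_{\ge0}$. Each of $R_{\le0}$ and $R_{\ge0}$ is the graded limit of a tower of square-zero extensions of $R_0$. The given section over $R_0$ thus lifts to both, and the two lifts glue.

The assertion for $\ST$ follows in the same way, without gradings. The last sentence of the proposition also follows from the smoothness of the sheaf of isomorphisms.
\end{proof}

\end{document}
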